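\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}\newcommand\C{\mathbb C}\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}\newcommand\E{\mathbb E}\renewcommand\P{\mathbb P}
\newcommand\Var{\operatorname{Var}}\newcommand\Cov{\operatorname{Cov}}
\newcommand\dist{\operatorname{dist}}\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{\varepsilon}\newcommand\CR{\mathcal R}\newcommand\CB{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[Nodal components of random trigonometric polynomials]{Random trigonometric polynomials in two variables: variance and central limit theorem for the number of nodal components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of connected components of the zero set of a random trigonometric polynomial of degree $n$ in two variables. The coefficients are iid with mean zero, variance one and finite moments, and may be discrete. We prove that the variance is asymptotic to a positive constant times $n^2$, that this constant is an affine function of the kurtosis, and that the central limit theorem holds. These appear to be the first such results for the Nazarov--Sodin count of a non-Gaussian field. The count has no Kac--Rice formula. In its place we use a decoupling inequality valid at almost macroscopic scales, together with the roughness of nodal lines.
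\end{abstract}

\maketitle

\noindent\textbf{Keywords.} Random polynomials, nodal components, universality, central limit theorem, maximal correlation

\section{Introduction}

The mean number of real roots of a random polynomial is, to leading order, insensitive to the law of the coefficients. The fluctuations are more delicate. For Gaussian trigonometric polynomials, Granville and Wigman \cite{GW} found the variance and proved a central limit theorem. Bally, Caramellino and Poly \cite{BCP} discovered that the variance changes with the fourth moment of the coefficients. Do, Nguyen and Nguyen removed their continuity assumption and so reached the Rademacher distribution.

\begin{theorem}[\cite{DNN}]\label{thm:DNN}
Let $a_k,b_k$ be iid copies of a variable $\xi$ with mean zero, variance one and sufficiently many moments. The number of roots of $\sum_{k\le n}(a_k\cos kt+b_k\sin kt)$ in a period has variance $\big(c_G+\frac2{15}(\E\xi^4-3)+o(1)\big)n$, where $c_G$ is the Gaussian constant.
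\end{theorem}

In two variables the roots become curves, and one asks for the number of connected components of the zero set. This is the quantity in Hilbert's sixteenth problem and in the Bogomolny--Schmit conjecture \cite{BS}. It is not local: two nearby pieces of curve may or may not join far away. Thus the Kac--Rice formula, on which Theorem \ref{thm:DNN} rests, does not compute it.

For Gaussian fields, Nazarov and Sodin \cite{NS} proved the law of large numbers. Later they proved a lower bound for the variance with a small power \cite{NS2}. Beliaev, McAuley and Muirhead \cite{BMM} obtained the variance and the central limit theorem for Gaussian fields with rapidly decaying covariance, and McAuley \cite{Mc} extended this to integrable covariance.

For non-Gaussian coefficients, the planar results we know of are of first order. Sartori \cite{Sa} proved universality of the expected count for spherical harmonics, and Angst, Pham and Poly \cite{APP} proved universality of the expected nodal length for trigonometric polynomials. Central limit theorems with general coefficients, such as that of Aguirre and Nguyen \cite{AN} for Weyl polynomials, concern one variable.

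We study the polynomial
\begin{equation}\label{eq:P}
P_n(x)=\frac1n\sum_{k\in\Lambda_n}\psi\Big(\frac kn\Big)\Big(a_k\cos\frac{k\cdot x}n+b_k\sin\frac{k\cdot x}n\Big),\qquad x\in\T_n=\R^2/2\pi n\Z^2 .
\end{equation}
Here $\Lambda_n=\Z^2\cap n\Omega$ with $\Omega=([0,1]\times(0,1])\cup((0,1]\times[-1,0])$, so that $\Lambda_n$ contains one point from each pair $\pm k$ of nonzero frequencies in $[-n,n]^2$. The weight $\psi$ is smooth and positive on $[-1,1]^2$ and is invariant under rotation by $\pi/2$. The main example is $\psi\equiv1$. Let $N_n$ be the number of connected components of $\{P_n=0\}$ in $\T_n$.

\begin{theorem}[main theorem]\label{thm:main}
There are constants $v_G$ and $v_4$, depending only on $\psi$, with $v_G>2v_4\ge0$ and the following property. Let $a_k,b_k$ be iid copies of a variable $\xi$ with mean zero, variance one and finite moments of all orders. Then
$$\lim_n\frac{\Var N_n}{n^2}=\sigma^2:=v_G+v_4(\E\xi^4-3)>0,\qquad \frac{N_n-\E N_n}{n}\xrightarrow{d}\mathbf N(0,\sigma^2).$$
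\end{theorem}

For Rademacher coefficients we get $\sigma^2=v_G-2v_4$. With probability $1-o(1)$ the zero set is smooth (Section \ref{sec:reduction}), and then the number of nodal domains is $N_n$ or $N_n+1$. So it obeys the same limit law. The limiting covariance is not integrable, so \cite{BMM,Mc} do not apply, and we treat Gaussian coefficients along the way.

The constant $v_4$ is given in \eqref{eq:constants}. It measures the response of the mean count to changes in the variances of the coefficients. The kurtosis does matter, even for weights that differ from $1$ only near the edge of the spectrum.

\begin{theorem}\label{thm:nonuniv}
For every $\delta\in(0,1)$ there is a weight $\psi$, equal to $1$ on $[-1+\delta,1-\delta]^2$, for which $v_4>0$.
\end{theorem}

We expect $v_4>0$ for $\psi\equiv1$ as well, but we do not prove it. Our treatment of large components is restricted to two dimensions.

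\section{Our methods}

The obstacle is that components occur at every scale up to $n$. A square of side $D$ can contain about $D$ components of diameter $D$, and there are $(n/D)^2$ such squares. Even if the squares were independent, each scale could therefore contribute a standard deviation of order $n$. We show that the squares are almost independent for $D$ up to $n^{1-\eps}$, even for discrete coefficients, and we improve the trivial count by a power. What remains is a smooth statistic, which we compare with the Gaussian case.

\subsection{Block moments}
Put $z_k=a_k-ib_k$, $z^x_k=z_ke^{ik\cdot x/n}$ and $e_y(\omega)=\psi(\omega)e^{i\omega\cdot y}$. Then
$$P^x(y):=P_n(x+y)=\frac1n\Re\sum_k z_k^xe_y(k/n).$$
The local limit is the Gaussian field $F(y)=\Re\int_\Omega e_y\,dZ$, where $Z$ is complex white noise. Its spectral density is $\psi^2/2$ on $[-1,1]^2$. We extend these real functions analytically to $\C^2$, and set
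$$Q_D=[-10D,10D]^2,\qquad \|h\|_D=\sup\{|h(u+iv)|:u\in[-11D,11D]^2,\ |v|\le\sqrt{\log D}\}.$$

For dyadic $s$, divide $\Omega$ into $2s^2$ squares of side $1/s$, nested as $s$ varies. This divides $\Lambda_n$ into lattice rectangles $B$, the \emph{blocks}, with sides $L+O(1)$, where $L=n/s$. Let $\omega_B$ be the center of the square of $B$, and let $u_k=s(k/n-\omega_B)$ for $k\in B$. For a fixed order $K$, define
$$J^x=(J^x_{B,\alpha})_{B,\,|\alpha|\le K},\qquad J^x_{B,\alpha}=\frac1L\sum_{k\in B}z^x_ku_k^\alpha .$$
We view $J^x$ as a real vector of dimension $O(s^2)$. It has the same covariance for all $x$ and $\xi$, and this covariance is uniformly nondegenerate when $L$ is large. The block moments with parameters $(s,K)$ are linear functions of those with larger parameters. Let $J^\infty$ be the corresponding vector for $F$.

Taylor expansion of $e_y$ at the points $\omega_B$ leads to the linear map
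$$(\CR J)(y)=\Re\sum_{B,\alpha}J_{B,\alpha}\frac{\partial^\alpha e_y(\omega_B)}{s^{1+|\alpha|}\alpha!}.$$
For $D\le s$ and every fixed $p\ge3$,
\begin{equation}\label{eq:taylor}
\|\CR J\|_D\ll D|J|,\qquad \big\|\,\|P^x-\CR J^x\|_D\big\|_{L^p}\ll D(D/s)^{K+1},
\end{equation}
and likewise for $F-\CR J^\infty$. Indeed, at each point the error is a linear form in the coefficients with $\ell^2$ norm $O((D/s)^{K+1}e^{O(\sqrt{\log D})})$. Now apply Rosenthal's inequality and the sub-mean value inequality.

\subsection{Characteristic functions and decoupling}
Fix a small $\tau>0$ and put $\kappa=\tau/10$.

\begin{condition}\label{c1}
A number $t$ satisfies Condition \ref{c1} at scale $L$ if $\|qt/2\pi\|_{\R/\Z}\ge L^{-1+\tau}$ for all integers $1\le q\le L^\tau$.
\end{condition}

\begin{condition}\label{c2}
Two points $\theta,\theta'\in\R^2$ satisfy Condition \ref{c2} at scale $L$ if, for some $i\in\{1,2\}$, both $\theta_i$ and $\theta_i'$ satisfy Condition \ref{c1} and $\|(\theta_i-\theta_i')/2\pi\|_{\R/\Z}\ge L^{-1+\tau}$.
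\end{condition}

The proportion of pairs that fail Condition \ref{c2} is $O(L^{-2+4\tau})$. The next estimate adapts the differencing method of \cite{DNN}; see also \cite{CN}. We write $\|p\|$ for the largest modulus of a coefficient of a polynomial $p$.

\begin{theorem}\label{thm:char}
Fix $K$ and $A$. Let $B$ be a block with $L$ large, and let $\theta,\theta'$ satisfy Condition \ref{c2}. Let $p,p'$ be complex polynomials of degree at most $K$ with $L^\kappa\le\|p\|+\|p'\|\le L^A$, and put
$$t_k=L^{-1}\big(p(u_k)e^{ik\cdot\theta}+p'(u_k)e^{ik\cdot\theta'}\big).$$
Then $|\E\exp(i\sum_{k\in B}\Re z_kt_k)|\le\exp(-\Omega(L^\kappa))$. If $p'=0$, it suffices that one coordinate of $\theta$ satisfies Condition \ref{c1}.
\end{theorem}

We apply this to one block at a time, in bounded dimension. Since maximal correlation tensorizes, we obtain the following inequality, in which $g$ may depend on almost $n^2$ variables.

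\begin{theorem}[decoupling]\label{thm:dec}
Fix $K,A$ and $\eps>0$.
\begin{enumerate}
\item If $\xi$ is Gaussian and $s\le n^{1/2}$, then $\Var\int_{\T_n}g(J^x)\,dx\ll n^2s^2\,\E g(J^0)^2$ for every bounded measurable $g$.
\item For general $\xi$, if $L\ge n^{\eps/2}$, $|g|\le n^A$ and $g$ is $n^A$-Lipschitz, then
$$\Var\int_{\T_n}g(J^x)\,dx\ll n^{2+4\tau}s^2\sup_x\E g(J^x)^2+1.$$
\end{enumerate}
\end{theorem}

\subsection{Counting components in a square}
An \emph{arc} is a simple continuous curve. We first work with $F$, proving bounds that survive small perturbations.

\begin{prop}\label{prop:robust}
For every $A$ there is $\eta\in(0,1)$ such that, with probability $1-O(D^{-A})$, every real entire function $h$ with $\|h-F\|_D\le D^{-3}$ has the following properties.
\begin{enumerate}
\item[(a)] At most $D^3$ components of $\{h=0\}$ are contained in $Q_D$.
\item[(b)] The set $\{h=0\}\cap Q_D$ contains at most $D^{1-\eta}$ disjoint arcs of diameter at least $D$.
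\end{enumerate}
\end{prop}

Part (b) follows the roughness argument of Aizenman and Burchard \cite{AB}. We verify their type of crossing hypothesis without positive association or integrable correlations. Both bounds pass to $P_n$ by the following lemma, where $\dist_D$ refers to $\|\cdot\|_D$.

\begin{lemma}\label{lem:transfer}
There is an absolute $c_0>0$ such that for $D\le n^{c_0}$, all $x$, and every set $E$ of real entire functions,
$$\P(P^x\in E)\le2\,\P\big(\dist_D(F,E)\le D^{-41}\big)+O(D^{-\infty}).$$
\end{lemma}

\subsection{The localized count and proof conclusion}
For a compact component $\gamma$ of $\{f=0\}\subset\R^2$, let $m(\gamma)$ be the center and $d(\gamma)$ the longer side of its axis-parallel bounding box. Put $d(\gamma)=\infty$ for other components. Fix a Lipschitz function $\chi\ge0$, supported in $[-1,1]^2$, with integral one. Let $\vartheta(t)=\min(1,(2-t)_+)$, and define
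$$\varphi_D(f)=\sum_{\gamma\text{ compact}}\vartheta\Big(\frac{d(\gamma)}D\Big)\frac1{(1+d(\gamma))^2}\,\chi\Big(\frac{m(\gamma)}{1+d(\gamma)}\Big),\qquad\Delta_D=\varphi_{2D}-\varphi_D\ge0 .$$
Only components inside $[-8D,8D]^2$ contribute to $\varphi_D$ and $\varphi_{2D}$, and only those with $d(\gamma)\ge D$ contribute to $\Delta_D$. Summing over components on the torus, with $d$ measured on a lift, we have
\begin{equation}\label{eq:intgeo}
\int_{\T_n}\varphi_D(P^x)\,dx=\sum_\gamma\vartheta(d(\gamma)/D).
\end{equation}

We choose the constants in the following order. First take a small absolute $c<c_0$, and let $D_*\asymp n^c$ be dyadic. Next let $\eta$ be given by Proposition \ref{prop:robust} with $A=30/c$. Finally put $\eps=\tau=c\eta/100$.

For a bounded functional $\varphi$, its \emph{smoothing with parameters} $(s,K,\varsigma)$ is
$$g(J)=\E\,\varphi(\CR(J+\varsigma W)),$$
where $W$ is a standard Gaussian vector. Its derivatives of order $p$ have operator norm $O(\varsigma^{-p}\sup|\varphi|)$. Let $\bar\varphi_D=\min(\varphi_D,D^4)$. Let $g_D$ be the smoothing of $\bar\varphi_D$ with $s$ the least power of two above $D^{1+\eta/4}$, with $K=K(\eta)$ large, and with $\varsigma=D^{-60}$. Put
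$$S_D=\int_{\T_n}g_D(J^x)\,dx .$$

\begin{prop}\label{prop:reduction}
For every $\xi$ as in Theorem \ref{thm:main}, $\Var(N_n-S_{D_*})=o(n^2)$.
\end{prop}

List the coefficients $a_k,b_k$ as $(X_i)$. A subscript $G$ means that they are standard Gaussian. For a statistic $S$, put
$$w_i(S)=\Cov_G(S,X_i^2),\qquad \mathcal K(S)=\frac1{4n^2}\sum_iw_i(S)^2 .$$
Thus $2n^2\mathcal K(S)$ is the squared Gaussian $L^2$ norm of the projection of $S$ onto the span of the $X_i^2-1$.

\begin{prop}\label{prop:gauss}
The limits
\begin{equation}\label{eq:constants}
v_G=\lim_n n^{-2}\Var_GN_n,\qquad v_4=\lim_n\mathcal K(N_n)
\end{equation}
exist, are finite, and satisfy $v_G>2v_4$.
\end{prop}

\begin{prop}\label{prop:cumulant}
Let $Y=(S_{D_*}-\E_GS_{D_*})/n$. Then $\E Y\to0$, $\E Y^2\to\sigma^2$ and $Y\xrightarrow{d}\mathbf N(0,\sigma^2)$.
\end{prop}

Since $\E\xi^4\ge1$, these three propositions give Theorem \ref{thm:main}.

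{\bf Notations.} We write $X\ll Y$, $X=O(Y)$ or $Y=\Omega(X)$ if $|X|\le CY$, where $C$ may depend on $\xi$, $\psi$ and the fixed parameters. The notation $O(D^{-\infty})$ means $O(D^{-A})$ for every $A$. The scale $D$ is always dyadic and larger than a suitable constant. We use the deterministic Harnack--B\'ezout bound $N_n\ll n^2$.

\section{Small ball probability and stability}

Call $f$ \emph{$\delta$-stable} on a set if $|f|+|\nabla f|\ge\delta$ there. Let $\nu_D(f)$ be the number of components of $\{f=0\}$ contained in $Q_D$.

\begin{lemma}\label{lem:stable}
Suppose that $f$ is $\delta$-stable on $Q_D$ and $\|h-f\|_{C^1(Q_D)}\le\delta'\le\delta/10$. Then $|\varphi(f)-\varphi(h)|\ll\nu_D(f)\,\delta'/\delta$ for $\varphi\in\{\varphi_D,\Delta_D\}$ and for their truncations.
\end{lemma}

\begin{proof}
Put $f_t=f+t(h-f)$. On $\{f_t=0\}\cap Q_D$ we have $|\nabla f_t|\ge\delta/2$. The vector field $-(h-f)\nabla f_t/|\nabla f_t|^2$ transports the zero sets with speed at most $2\delta'/\delta$. Its flow matches the contributing components, changing $m(\gamma)$ and $d(\gamma)$ by $O(\delta'/\delta)$. The summands are uniformly Lipschitz in these quantities.
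\end{proof}

\begin{lemma}\label{lem:coarse}
Let $D\le D_*$. For every $x$, the function $P^x$ is $D^{-40}$-stable on $Q_D$ with probability $1-O(D^{-28})$. If $g$ is a smoothing of $\bar\varphi_D$ with $D^{1+\eta/4}\le s\le D^2$, $K\ge K(\eta)$ and $\varsigma\le D^{-60}$, then
$$\|g(J^x)-\bar\varphi_D(P^x)\|_{L^2}\ll D^{-10}.$$
\end{lemma}

\begin{proof}
Let $\delta=2D^{-40}$. With probability $1-O(D^{-\infty})$ we have $\|F\|_{C^2(Q_D)}\le D^5$. The vector $(F,\nabla F)(y)$ has bounded density in $\R^3$. A net of mesh $\delta D^{-5}$ then shows that $F$ fails to be $\delta$-stable with probability $O(D^{12}\delta^{-2}\delta^3)$. Lemma \ref{lem:transfer} and Cauchy's estimates give the first claim.

By \eqref{eq:taylor}, $\|P^x-\CR(J^x+\varsigma W)\|_D\ll D^{-55}$ with probability $1-O(D^{-\infty})$. By Proposition \ref{prop:robust} and Lemma \ref{lem:transfer}, $\nu_D(P^x)\le D^3$ with probability $1-O(D^{-30})$. On these events Lemma \ref{lem:stable} gives an error $O(D^{-12})$. Their complement contributes $O(D^4D^{-14})$ in $L^2$.
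\end{proof}

Much finer stability holds away from a small set. Take a dyadic $s_0\asymp n^\tau$ and put $L_0=n/s_0$. Let $\CB$ be the set of $y\in\T_n$ such that neither coordinate of $y/n$ satisfies Condition \ref{c1} at scale $L_0$. It is covered by $O(n^{4\tau})$ squares of side $O(n^{2\tau})$.

\begin{lemma}\label{lem:fine}
With probability $1-O(n^{-30})$, $P_n$ is $n^{-40}$-stable on $\T_n\setminus\CB$.
\end{lemma}

\begin{proof}
Fix $y\notin\CB$ and $\delta\asymp n^{-40}$. Condition on all coefficients outside one block $B$ with $s=s_0$. In the contribution of $B$ to $(P_n,\nabla P_n)(y)$, replace $\psi$ by its Taylor polynomial $\tilde\psi$ at $\omega_B$, of a large fixed order. With probability $1-O(n^{-\infty})$ this changes the contribution by less than $\delta$. Call the resulting vector $V$.

For $t=(t_0,t')\in\R^3$, the form $t\cdot V$ is as in Theorem \ref{thm:char}, with $\theta=y/n$, $p'=0$ and
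$$p(u)=s_0^{-1}\tilde\psi(\omega)(t_0+it'\cdot\omega),\qquad\omega=\omega_B+u/s_0 .$$
Since $|t|/s_0^2\ll\|p\|\ll|t|$, the characteristic function of $V$ is $O(n^{-\infty})$ for $n\le|t|\le1/\delta$. Esseen's inequality shows that $V$ lies in any given ball of radius $O(\delta)$ with probability $O(n^3\delta^3)$.

Finally, $\|P_n\|_{C^2}\le n^2$ with probability $1-O(n^{-\infty})$. Take a union bound over a net in $\T_n\setminus\CB$ of mesh $\delta n^{-2}$, which has $O(n^6\delta^{-2})$ points.
\end{proof}

\section{Decoupling: proof of Theorem \ref{thm:dec}}

\subsection{Gaussian coefficients}
Let $\Pi$ be the orthogonal projection of $\C^{\Lambda_n}$ onto the vectors that are polynomials of degree at most $K$ on each block. Let $U_xz=z^x$ and $\Pi_x=U_x^*\Pi U_x$. Then $J^x$ is a function of $\Pi_xz$. The diagonal entries of $\Pi$ are $O(L^{-2})$, and integration over $x$ removes the other entries. Hence $\|\int\Pi_x\,dx\|\ll n^2L^{-2}=s^2$.

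For $q\ge1$, let $g_q^x$ be the kernel of the $q$-th Wiener chaos of $g(J^x)$. Its norm does not depend on $x$, and it lies in the range of $\Pi_x\otimes I$, the tensor products being over $\R$. For every unit tensor $f$,
$$\int\langle g_q^x,f\rangle\,dx\le\|g^0_q\|\,|\T_n|^{1/2}\Big(\int\|(\Pi_x\otimes I)f\|^2dx\Big)^{1/2}\ll ns\|g_q^0\|.$$
Summing over $q$ proves (1).

\subsection{General coefficients}
Put $\theta=x/n$, $\theta'=x'/n$, and
$$\mathcal D(\beta)=\prod_{i=1}^2\big(1+L\|\beta_i/2\pi\|_{\R/\Z}\big)^{-1},\qquad\rho=L^{-2}+\sum_{0\ne(j,j')\in\{-2,\dots,2\}^2}\mathcal D(j\theta+j'\theta').$$
The average of $\rho$ over $(x,x')$ is $O(L^{-2}\log^2L)$. Call the pair \emph{generic} if it satisfies Condition \ref{c2} and $\rho\le L^{-\tau}$. The other pairs have proportion $O(L^{-2+4\tau})$, and for them we use the Cauchy--Schwarz inequality. Since $|\T_n|^2L^{-2}\asymp n^2s^2$, it suffices to prove for generic pairs that
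\begin{equation}\label{eq:cov}
|\Cov(g(J^x),g(J^{x'}))|\ll\rho(\log L)^{O(1)}\sup_y\E g(J^y)^2+n^{-4}.
\end{equation}

\textbf{Step 1: one block.} Let $R$ be a large constant. Let $V,V'$ be the parts of $J^x,J^{x'}$ belonging to one block, each normalized to have identity covariance. Add to them independent Gaussian noises of size $L^{-R}$. Because $g$ is $n^A$-Lipschitz and $L\ge n^{\eps/2}$, doing this in every block does not affect \eqref{eq:cov}.

Before the noise is added, the joint cumulants of $(V,V')$ of order $j\ge3$ are $O(L^{2-j})$. Every mixed cumulant, that is, one involving both vectors, is $O(\rho)$. For order at least four this holds since $\rho\ge L^{-2}$. For orders two and three, a mixed cumulant is a combination of sums
$$L^{-2}\sum_{k\in B}r(u_k)e^{ik\cdot(j\theta+j'\theta')},$$
with $r$ a bounded polynomial and $(j,j')$ as in the definition of $\rho$. Summation by parts bounds each such sum by $O(\mathcal D(j\theta+j'\theta'))$.

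Let $\phi(t,t')$ be the characteristic function of the noisy pair. For $|t|+|t'|\ll L^\kappa$, the logarithm of $\phi$ equals $-(|t|^2+|t'|^2)/2$ plus a polynomial of bounded degree, up to an error $O(L^{-3R/2})$. In this range the polynomial is $O(L^{-\tau/2})$, so we may expand its exponential to a bounded order. Up to the same error, we find that
\begin{itemize}
\item $\phi(t,0)$ is $e^{-|t|^2/2}$ times $1$ plus a polynomial with coefficients $O(1/L)$ and no constant term;
\item $\phi(t,t')-\phi(t,0)\phi(0,t')$ is $e^{-(|t|^2+|t'|^2)/2}$ times a polynomial with coefficients $O(\rho)$.
\end{itemize}
The remaining frequencies are negligible. Up to $L^{R+1}$ this follows from Theorem \ref{thm:char}, and beyond that from the noise.

Let $\mathfrak g$ be the standard Gaussian density. Fourier inversion gives, for the marginal and joint densities,
\begin{align*}
f_V(y)&=\mathfrak g(y)\big(1+L^{-1}r_1(y)\big)+O(L^{-R}),\\
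f_{V,V'}(y,y')-f_V(y)f_{V'}(y')&=\rho\,\mathfrak g(y)\mathfrak g(y')r_2(y,y')+O(L^{-R}),
\end{align*}
and similarly for $f_{V'}$. Here $r_1,r_2$ are polynomials with bounded degree and coefficients, and $\int\mathfrak gr_1=0$.

Let $O=\{\mathfrak g\ge L^{-R/4}\}$, a ball of radius $O(\sqrt{\log L})$. Integrating the first formula shows that $(V,V')\in O\times O$ with probability $1-O(L^{-R/5})$. On $O\times O$ we have $f_{V,V'}=f_Vf_{V'}(1+O(\rho(\log L)^{O(1)}))$. The same relation therefore holds for the law conditioned on $O\times O$ and its marginals. Under this law the maximal correlation of $V$ and $V'$ is $O(\rho(\log L)^{O(1)})$.

\textbf{Step 2: all blocks.} Condition on $O\times O$ in every block. The excluded event has probability $O(n^2L^{-R/5})$, which is negligible for large $R$. The pairs from different blocks remain independent.

By Witsenhausen's theorem \cite{Wi}, for independent pairs $(V_B,V_B')$ the maximal correlation between $(V_B)_B$ and $(V'_B)_B$ is the largest of the maximal correlations of the pairs. This proves \eqref{eq:cov}. \qed

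\section{Proof of Proposition \ref{prop:robust}}

The Cameron--Martin space of $F$ consists of the real $L^2$ functions with spectrum in $[-1,1]^2$, with a norm comparable to the $L^2$ norm. Throughout we assume $\|F\|_D\le D$, which fails with probability $O(D^{-\infty})$.

\subsection{Proof of (a)}
Put $H_f=(f,\partial_1f)$. At a highest point of a compact component of $\{h=0\}$ we have $H_h=0$. By a union bound over lattice points and stationarity, it suffices to show that $H_h$ has $O(\log^2D)$ zeros in $\{|w|<2\}\subset\C^2$, with probability $1-O(D^{-\infty})$.

Let $\delta=D^{-2}$ and fix a large integer $m$. We claim that with probability $1-O(\delta^{m/100})$, we have $|H_F|>\delta$ on one of the spheres $|w|=j$, where $2\le j\le m+1$.

Granting this, $|H_h|>\delta/2$ on that sphere. The Taylor polynomial of $H_h$ of degree $O(\log D)$ approximates it there to within $\delta/4$. Both maps have finitely many zeros inside the sphere, since compact analytic sets are finite. The theorems of Rouch\'e and B\'ezout bound the number of zeros of $H_h$ by $O(\log^2D)$.

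To prove the claim, suppose that $|H_F(w_j)|\le\delta$ at points $w_j=u_j+iv_j$ with $|w_j|=j$. We may assume that the first two derivatives of $F$ are at most $\delta^{-1/1000}$ on $\{|w|\le m+2\}$. Put $\lambda=\delta^{1/24}$. There is a set $I$ of at least $m/2$ indices on which either always $|v_j|\ge\lambda$ or always $|v_j|<\lambda$.

\emph{First case.} For such points, $(H_F(w_j))_{j\in I}$ has density $O(\lambda^{-12|I|})$ in $\R^{4|I|}$. To see this, it is enough to realize any bounded data by a Cameron--Martin function of norm $O(\lambda^{-3})$.

For $i\ne j$, the point $w_j$ is at distance $\Omega(1)$ from $w_i$ and $\bar w_i$, and it is at distance at least $2\lambda$ from $\bar w_j$. Multiply an affine function by squares of affine functions vanishing at these other points. This gives a complex polynomial $q_j$, with coefficients $O(\lambda^{-3})$, that has a prescribed $1$-jet at $w_j$ and zero $1$-jet at all the other points. The real polynomial $\sum_j(q_j(w)+\overline{q_j(\bar w)})$ then has prescribed $1$-jets at all the $w_j$. Finally, multiply it by a fixed real Schwartz function with spectrum in the unit disc and no zeros in $\{|w|\le m+2\}$, adjusting the prescribed jets accordingly.

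Using nets of mesh $\delta$ on the three-dimensional spheres, this case has probability
$$O\big((\delta^{-3}\,\delta^{4-4/1000}\lambda^{-12})^{|I|}\big).$$

\emph{Second case.} Now $|H_F(u_j)|\ll\lambda\delta^{-1/1000}$ at real points within $\lambda$ of the circles $|u|=j$. The same interpolation, without conjugate points, shows that $(H_F(u_j))_{j\in I}$ has bounded density in $\R^{2|I|}$. Using nets of mesh $\lambda$, this case has probability $O((\lambda^{-1}\lambda^2\delta^{-2/1000})^{|I|})$.

Both bounds are $O(\delta^{m/100})$, which proves the claim.

\subsection{A crossing estimate}
Consider squares of arbitrary orientation, each with a marked pair of opposite sides. A square is \emph{crossed} in a set if a path in their intersection joins the marked sides. Let $2Q$ be the concentric double of $Q$.

\begin{lemma}\label{lem:cross}
Let $Q^1,\dots,Q^m$, with $m\le D^2$, have side lengths in $[D^{1/2},D]$ and disjoint doubles. The probability that all of them are crossed in $\{F\ge-D^{-3}\}$ is at most $2e^{-c_1m}+O(D^{-\infty})$, where $c_1>0$ depends only on $\psi$.
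\end{lemma}

\begin{proof}
Choose a Schwartz function $q\ge0$, positive on the disc of radius $2$, with spectrum in the unit disc. After multiplying $q$ by a small constant, we can write $F=q*W+F'$. Here $W$ is white noise, and $F'$ is an independent stationary Gaussian field with bounded spectral density supported in $[-1,1]^2$.

The fields $f_i=q*(W1_{2Q^i})$ are independent. With probability $1-O(D^{-\infty})$, each differs from $q*W$ by less than $D^{-3}$ on $Q^i$. For a continuous function $f$, let
$$\pi_i(f)=\P\big(Q^i\text{ is crossed in }\{f+f_i\ge-2D^{-3}\}\big).$$
It suffices to bound $\E\prod_i\pi_i(F')$.

Given a function $h$, let $h_v=\sup_v|h|$ for each unit lattice square $v$ meeting $Q^i$. Shifting $W$ by $C\sum_vh_v1_v$ raises $f_i$ by at least $|h|$ on $Q^i$. Crossing is a monotone event, and a Cameron--Martin shift changes probabilities by at most its norm. (Such shifts are a standard tool in Gaussian percolation; see \cite{MV}.) Hence
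\begin{equation}\label{eq:lip}
|\pi_i(f+h)-\pi_i(f)|\ll\Big(\sum_vh_v^2\Big)^{1/2}.
\end{equation}

A crossing in $\{F>0\}$ excludes a crossing between the other two sides in $\{F<0\}$. By symmetry these two events have the same probability, which is therefore at most $1/2$. Applying \eqref{eq:lip} with $h=-4D^{-3}$ gives $\E\pi_i(F')\le1/2+O(D^{-2})$.

For band-limited $h$, the sum of $h_v^2$ over all unit squares is $O(\|h\|_{L^2}^2)$, by the Sobolev and Bernstein inequalities. So by \eqref{eq:lip}, $\sum_i\pi_i(F')$ is an $O(\sqrt m)$-Lipschitz function of the white noise generating $F'$. By Gaussian concentration it exceeds $3m/4$ with probability $e^{-\Omega(m)}$. Otherwise $\prod_i\pi_i(F')\le e^{-m/4}$.
\end{proof}

\subsection{Proof of (b)}
Fix a large integer $M$. Put $r_j=M^jD^{1/2}$, and let $\ell$ be maximal with $r_\ell\le D/2$. An arc has \emph{level $j$} if it runs from a point $a$ until it first reaches distance $r_j$ from $a$.

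Cut an arc of level $j\ge1$ into consecutive arcs of level $j-1$, its \emph{children}, and discard the incomplete last piece. There are at least $M$ children. Call the arc \emph{straight} if there are exactly $M$. Iterating from level $\ell$ down to level $0$ produces a tree.

\textbf{Step 1: few ancestors are straight.} We show that with probability $1-O(D^{-A})$ the following holds for all arcs of level $\ell$ in $\{F\ge-D^{-3}\}\cap Q_D$: every leaf has fewer than $\ell/2$ straight ancestors.

Consider a straight arc of level $j$ with endpoints $a,b$, and put $r=r_{j-1}$. Its cut points form a polygon of length at most $(M+1)r$, whereas $|a-b|=Mr$. So they lie in an ellipse with foci $a,b$ and semiminor axis at most $\sqrt Mr$. The whole arc thus stays within $2\sqrt Mr$ of the line $ab$.

Round $a$ to a grid of mesh $r$, and round the direction of $b-a$ to within $1/M$. Along the rounded segment we can place at least $\sqrt M/31$ squares of side $10\sqrt Mr$ that have disjoint doubles and are all crossed by the arc.

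Now suppose that a leaf has at least $\ell/2$ straight ancestors. Round its initial point to a point $y$ in a grid of mesh $r_0$. At each straight level $j$, discard the at most two squares whose doubles meet the disc of radius $4r_{j-1}$ about $y$. All doubles from lower levels lie in this disc. We are left with at least $\ell\sqrt M/80$ crossed squares with disjoint doubles.

There are at most $O(D^2)(CM^3)^\ell$ choices for $y$, the straight levels and the rounded data. By Lemma \ref{lem:cross}, the total probability is
$$O\big(D^2(CM^3)^\ell e^{-c_1\ell\sqrt M/80}\big)+O(D^{-\infty}).$$
Since $\ell\sim\log D/(2\log M)$, this is $O(D^{-A})$ for $M$ large in terms of $A$.

\textbf{Step 2: counting leaves.} An arc in $\{h=0\}\cap Q_D$ of diameter at least $D$ lies in $\{F\ge-D^{-3}\}$ and contains an arc of level $\ell$. Give this root mass one, and divide the mass of each arc equally among its children. By Step 1, each leaf has mass at most $M^{-\ell}(1+1/M)^{-\ell/2}$. So there are $\Omega(D^{1/2+2\eta})$ leaves, for some $\eta=\eta(M)>0$.

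Draw the horizontal and vertical lines with spacing $r_0/2$. Every leaf meets one of them at an interior point of the leaf. The values of $F$ at finitely many distinct points have a bounded joint density. Hence, with probability $1-O(D^{-\infty})$, $\sup|F|\ge1/D$ on each of the $O(D^{3/2})$ unit segments that make up this grid in $Q_D$. Jensen's formula then shows that $h$ has $O(\log D)$ zeros on each segment.

Thus disjoint arcs have $O(D^{3/2}\log D)$ leaves in total, and the number of arcs is $O(D^{1-2\eta}\log D)$. \qed

\section{Proof of Lemma \ref{lem:transfer}}

We iterate the Lindeberg replacement on nested events, in the spirit of \cite{TV}. Take $s=D^2$, and take $K$ so large that both $\|P^x-\CR J^x\|_D$ and $\|F-\CR J^\infty\|_D$ are at most $D^{-42}$ with probability $1-O(D^{-\infty})$. Let $\delta=D^{-44}$, and let $E_j$ be the closed $j\delta$-neighborhood of $\{J:\dist_D(\CR J,E)\le D^{-42}\}$.

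Consider all hybrid coefficient vectors, whose independent coordinates are each distributed as $\xi$ or as a standard Gaussian. Let $p_j$ be the maximum of $\P(J^x\in E_j)$ over the hybrids. Mollification in dimension $O(D^4)$ gives functions $1_{E_j}\le\phi_j\le1_{E_{j+1}}$ with third derivatives $O(D^C)$, where $C$ is absolute.

Replace the coefficients by Gaussians one at a time. A coefficient $X_i$ contributes $O(|X_i|s/n)$ to $J^x$. If $c_0$ is small, this is less than $\delta$ with probability $1-O(n^{-\infty})$. The terms of order at most two in the Taylor expansion of $\phi_j$ cancel. The remainder vanishes unless the current hybrid lies in $E_{j+3}$, apart from an event of probability $O(n^{-\infty})$. Summing over the $O(n^2)$ replacements gives, for small $c_0$,
$$p_j\le\P_G(J^x\in E_{j+1})+n^{-1/2}p_{j+3}+O(n^{-\infty}).$$
Iterating $m$ times yields $p_0\le2\,\P_G(J^x\in E_{3m})+O(n^{-m/2})$.

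The covariance matrices of $J^x$ and $J^\infty$ differ by $O(s/n)$ in norm. So in the Gaussian case these vectors can be coupled to within $\delta$ with probability $1-O(n^{-\infty})$. By \eqref{eq:taylor}, $J^\infty\in E_{3m+1}$ implies $\dist_D(F,E)\le D^{-41}$, apart from an event of probability $O(D^{-\infty})$. Since $m$ is arbitrary, the lemma follows. \qed

\section{Proof of Proposition \ref{prop:reduction}}\label{sec:reduction}

Let $D^*\asymp n^{1-2\eps}$ be dyadic. By \eqref{eq:intgeo},
\begin{equation}\label{eq:split}
N_n=\int\varphi_{D_*}(P^x)\,dx+\sum_{D_*\le D<D^*}\int\Delta_D(P^x)\,dx+N',
\end{equation}
where $N'$ is nonnegative and at most the number of components with $d(\gamma)\ge D^*$.

\textbf{Step 1: truncation and the largest components.} Let $\mathcal E$ be the event that $P^x$ has properties (a) and (b) at scale $D_*$ for all $x$ in a $D_*$-net of $\T_n$. By Proposition \ref{prop:robust} and Lemma \ref{lem:transfer}, $\P(\mathcal E^c)\ll n^{-28}$. Since $N_n\ll n^2$, we may ignore $\mathcal E^c$ in $L^2$ estimates.

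A component with $d(\gamma)\ge D\ge D_*$ contains $\Omega(D/D_*)$ disjoint arcs of diameter $D_*$. On $\mathcal E$, a square of side $R\ge D$ contains $O((R/D_*)^2D_*^{1-\eta})$ disjoint nodal arcs of diameter $D_*$. Taking $R\asymp D$ and $R\asymp n$ gives
$$\Delta_D(P^x)\le C_1D^{-1}D_*^{-\eta},\qquad N'\ll n^2D_*^{-\eta}/D^*=o(n).$$
So in \eqref{eq:split} we may drop $N'$ and replace $\Delta_D$ by $\bar\Delta_D=\min(\Delta_D,C_1D^{-1}D_*^{-\eta})$. By (a), we may also replace $\varphi_{D_*}$ by $\bar\varphi_{D_*}$.

\textbf{Step 2: fine smoothing.} Let $\varphi$ be one of these truncated functionals, at scale $D$. Let $\tilde g$ be its smoothing with $\varsigma=n^{-60}$ and a large fixed order $K'\ge K$. We take $s\asymp Dn^\eps$ for $\bar\Delta_D$, and $s=D_*^2$ for $\bar\varphi_{D_*}$. By \eqref{eq:taylor}, $\|P^x-\CR(J^x+\varsigma W)\|_D\le n^{-50}$ with probability $1-O(n^{-\infty})$.

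If $x+Q_D$ avoids $\CB$, then Lemmas \ref{lem:stable} and \ref{lem:fine} give $\|\tilde g(J^x)-\varphi(P^x)\|_{L^2}\ll n^{-8}$. The other points $x$ form a set of area $O(n^{4\tau}D^2)$. Hence
$$\Big\|\int\big(\tilde g(J^x)-\varphi(P^x)\big)dx\Big\|_{L^2}\ll1+n^{4\tau}D^2\sup|\varphi| .$$
This is $O(n^{1+4\tau-c\eta})$ for $\bar\Delta_D$, and $O(n^{4\tau+6c})$ for $\bar\varphi_{D_*}$. The sum over all $O(\log n)$ scales is $o(n)$.

\textbf{Step 3: decoupling.} For $\varphi=\bar\Delta_D$, Theorem \ref{thm:dec}(2) gives
$$\Var\int\tilde g(J^x)\,dx\ll n^{2+4\tau}(Dn^\eps)^2D^{-2}D_*^{-2\eta}\ll n^{2-c\eta}.$$
The standard deviations therefore sum to $o(n)$.

For $\varphi=\bar\varphi_{D_*}$, the difference $\tilde g-g_{D_*}$ is a function of the block moments with parameters $(D_*^2,K')$. By Lemma \ref{lem:coarse}, its $L^2$ norm is $O(D_*^{-10})$ at every $x$. Theorem \ref{thm:dec}(2) bounds the variance of its integral by $O(n^{2+4\tau}D_*^{-16})=o(n^2)$. This proves the proposition. \qed

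The set $\CB$ is covered by $O(n^{4\tau})$ translates of $Q_{D_*}$. So Lemmas \ref{lem:coarse} and \ref{lem:fine} also show that the zero set is smooth with probability $1-o(1)$, as stated in the introduction.

\section{Gaussian constants: proofs of Proposition \ref{prop:gauss} and Theorem \ref{thm:nonuniv}}

In this section the coefficients are Gaussian, so $P_n$ is stationary.

\subsection{Existence of the limits}
Let $D<D_*$. Outside an event of probability $O(D^{-30})$, properties (a) and (b) give $\bar\varphi_{2D}(P^0)-\bar\varphi_D(P^0)=\Delta_D(P^0)\ll D^{-1-\eta}$. With Lemma \ref{lem:coarse}, this yields $\|g_{2D}-g_D\|_{L^2}\ll D^{-1-\eta}$. By Theorem \ref{thm:dec}(1), $\Var(S_{2D}-S_D)\ll n^2D^{-3\eta/2}$. Summing the standard deviations and using Proposition \ref{prop:reduction}, we obtain
$$\limsup_n n^{-2}\Var(N_n-S_D)\ll D^{-3\eta/2}.$$
It therefore suffices to prove that $n^{-2}\Var S_D$ and $\mathcal K(S_D)$ converge for fixed $D$.

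The function $g_D$ is smooth, bounded, even and independent of $n$. For fixed $x$, the Gaussian vector $(J^0,J^x)$ converges in law. By summation by parts, the largest canonical correlation of $J^0$ and $J^x$ is $O_D(\prod_i(1+|x_i|)^{-1})$ for $|x_i|\le\pi n$. Since $g_D$ is even, its Hermite expansion has no linear term, and so
$$|\Cov(g_D(J^0),g_D(J^x))|\ll_D\prod_i(1+|x_i|)^{-2}.$$
Dominated convergence gives the limit of $n^{-2}\Var S_D$.

Write $J^x=\sum_iX_iv_i(x)$. Integration by parts gives
$$w_i(S_D)=\E\,\partial_i^2S_D=\int\big(\E\nabla^2g_D(J^0)\big)[v_i(x),v_i(x)]\,dx .$$
If $X_i$ has frequency $k$, this equals a fixed piecewise polynomial function of $k/n$, up to a uniform $o(1)$. So $\mathcal K(S_D)$ converges as a Riemann sum.

\subsection{Positivity}
We use level shifts, as in \cite{BMM}, but we must now isolate the higher chaoses. Let $N_n^{\ge4}$ be the projection of $N_n$ onto the chaoses of order at least four. Then $v_G-2v_4\ge\liminf n^{-2}\E(N_n^{\ge4})^2$. Suppose, for a contradiction, that $\|N_n^{\ge4}\|_{L^2}=o(n)$ along a subsequence.

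Let $U,U'$ be discs of radius $R$ at distance $R$ from each other. Let $q$ be a Schwartz function with integral one and spectrum in the open unit disc. Let $h$ be the periodization of $q*(1_U-1_{U'})$. It has mean zero, so it has the form \eqref{eq:P} with a deterministic coefficient vector $\zeta$. Let $\zeta^x$ be the coefficient vector of its translate by $x$. For fixed $R$, the function $\langle\zeta,\zeta^x\rangle$ is the periodization of a fixed Schwartz function of $x$.

Write $N(f)$ for the number of components of $\{f=0\}$ in $\T_n$. By stationarity and the Cameron--Martin formula,
$$\mu(t):=\E N(P_n+th)-\E N(P_n)=\E(N_nZ_t),\qquad Z_t=\frac1{|\T_n|}\int\big(e^{t\langle\zeta^x,X\rangle-t^2|\zeta|^2/2}-1\big)dx .$$
Here $\E Z_t^2=|\T_n|^{-1}\int(e^{t^2\langle\zeta,\zeta^x\rangle}-1)\,dx\ll_{t,R}n^{-2}$. The odd chaoses of $N_n$ vanish, and the second chaos of $Z_t$ is proportional to $t^2$. Thus, along the subsequence,
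\begin{equation}\label{eq:quadratic}
\mu(2t)-4\mu(t)\to0\qquad\text{for all fixed }t\text{ and }R.
\end{equation}

We now compute $\mu(t)$ geometrically. Let $u,v$ be bounded in $C^3$. Almost surely, along the path $f_r=P_n+u+rv$, $0\le r\le1$, the count changes only at nondegenerate solutions of $f_r(x)=0$, $\nabla f_r(x)=0$, and by at most one at each. The Jacobian of this system in $(x,r)$ is $\pm v\det\nabla^2f_r$. The Kac--Rice formula \cite[Chapter 6]{AW} gives
\begin{equation}\label{eq:KR}
|\E N(P_n+u+v)-\E N(P_n+u)|\ll\int|v| .
\end{equation}
Put $\nu_n(t)=\E N(P_n+t)/|\T_n|$, an even function of $t$. Following constant shifts from $t$ to infinity in the same way gives $\nu_n(t)\ll e^{-\Omega(t^2)}$. On the other hand, $\nu_n(0)$ tends to the Nazarov--Sodin constant of $F$, which is positive \cite{NS}.

Let $\tilde h$ be a cutoff, bounded in $C^3$, equal to $1$ on $U$, to $-1$ on $U'$, and to $0$ outside their $1$-neighborhoods. Since $\int|h-\tilde h|\ll R$, \eqref{eq:KR} lets us replace $h$ by $\tilde h$ in $\mu(t)$ at a cost $O_t(R)$.

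By Kac--Rice, the expected number of components meeting the two transition annuli is $O_t(R)$. Indeed, such a component either meets a boundary circle or has a highest point in an annulus. Also, averaging over translations shows that the expected number of components of $\{P_n+t=0\}$ inside $U$ is $|U|\nu_n(t)+O_t(R)$. Therefore
$$\mu(t)=2\pi R^2(\nu_n(t)-\nu_n(0))+O_t(R).$$
With \eqref{eq:quadratic}, this gives $\nu_n(2t)-4\nu_n(t)+3\nu_n(0)=O_t(1/R)+o(1)$. Taking first $t$ and then $R$ large, we reach a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:nonuniv}}
Choose a smooth $\beta\ge0$, invariant under rotation by $\pi/2$, that vanishes exactly on $[-1+\delta,1-\delta]^2$. Let $\psi_t=e^{-t\beta}$. Differentiating the Gaussian density and applying the Cauchy--Schwarz inequality gives
$$\Big|\frac d{dt}\frac{\E N_n}{n^2}\Big|\ll\mathcal K(N_n)^{1/2}.$$
Our estimates depend on $\psi$ only through $\min\psi$ and finitely many derivative bounds. So the right side is bounded uniformly for large $n$ and for $t$ in a compact interval.

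If $v_4(\psi_t)=0$ for all $t\ge0$, dominated convergence shows that the Nazarov--Sodin constant of $\psi_t$ does not depend on $t$. Kurlberg and Wigman \cite{KW} proved that this constant is continuous under weak convergence of spectral probability measures supported in a fixed disc. As $t\to\infty$, it therefore tends to the constant of the uniform measure on the smaller square. By scaling, this is $(1-\delta)^2$ times its positive value at $t=0$, a contradiction. \qed

\section{Cumulant expansion: proof of Proposition \ref{prop:cumulant}}

Write $S=S_{D_*}$, $g=g_{D_*}$ and $w_i=w_i(S)=\E_G\partial_i^2S$. Let $\Gamma$ denote any quantity of size $O(D_*^C)$ with $C$ absolute. We choose $c$ so small that every such quantity below is $O(n^{1/2})$. The dimension of $J^x$ and the first five derivatives of $g$ are at most $\Gamma$.

\textbf{Step 1: derivatives of $S$.} Recall that $J^x=\sum_iX_iv_i(x)$, where $|v_i|\ll s/n$ and $v_i$ has frequencies $\pm k$. Parseval's identity gives
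\begin{equation}\label{eq:bessel}
\int\Big|\sum_iy_iv_i(x)\Big|^2dx\ll s^2|y|^2,\qquad\text{and dually}\qquad\sum_i\Big(\int H\cdot v_i\Big)^2\ll s^2\int|H|^2 .
\end{equation}
Every partial derivative of $S$ of order $p\le5$ is at most $\Gamma n^{2-p}$. Moreover, at every point,
\begin{equation}\label{eq:der}
|\nabla S|\le\Gamma n,\qquad\|\nabla^2S\|_{op}\le\Gamma,\qquad|\nabla\partial_i^2S|\le\frac\Gamma n,\qquad\sum_i(\partial_i^3S)^2\le\frac\Gamma{n^2}.
\end{equation}
The first three bounds follow from \eqref{eq:bessel}. The last is Bessel's inequality, since $v_i^{\otimes3}$ has only the frequencies $\pm k,\pm3k$.

\textbf{Step 2: moments.} For $t\in[0,1]$, take coefficients $X_i=\sqrt t\,\xi_i+\sqrt{1-t}\,G_i$, where the $\xi_i$ are copies of $\xi$ and the $G_i$ are independent standard Gaussians. The moment form of the Efron--Stein inequality \cite{BBLM} bounds $\|H-\E H\|_{L^p}$ by a constant times the $L^p$ norm of the square function of the resampling differences. By Taylor's formula,
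\begin{equation}\label{eq:ES}
\|H-\E H\|_{L^p}\ll_p n^{o(1)}\big(\sup|\nabla H|+n\max_j\sup|\partial_j^2H|\big).
\end{equation}

By Lindeberg replacement, $\E\nabla g(J^x)$ and $\E\nabla^2g(J^x)$ are within $\Gamma/n$ of their Gaussian values, which do not depend on $x$. Since $\int v_i=0$, \eqref{eq:bessel} gives $|\E\nabla S|\le\Gamma$. Likewise $|\E\partial_i^2S-w_i|\le\Gamma/n$. Combining these facts with \eqref{eq:der} and \eqref{eq:ES}, we obtain for every fixed $p$
\begin{equation}\label{eq:mom}
\|Y-\E Y\|_{L^p}+\|\partial_iS\|_{L^p}\le\Gamma,\qquad\|\partial_i^2S-w_i\|_{L^p}\le\frac\Gamma n,\qquad\Big\|\sum_iw_i\partial_iS\Big\|_{L^p}\le\Gamma n.
\end{equation}
For the last bound we used $|w|\le\Gamma n$.

\textbf{Step 3: interpolation.} Let $\Phi(y)$ be $y$, $y^2$ or $e^{i\lambda y}$, and let $\kappa_j$ be the cumulants of $\xi$. We use the cumulant expansion (see \cite{LP})
$$\E\,\xi f(\xi)=\sum_{j\le3}\frac{\kappa_{j+1}}{j!}\E f^{(j)}(\xi)+O\Big(\E(1+|\xi|)^5\sup_{|y|\le|\xi|}|f^{(4)}(y)|\Big).$$
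It gives
$$\frac d{dt}\E\Phi(Y)=\frac{\kappa_3\sqrt t}4\sum_i\E\,\partial_i^3\Phi(Y)+\frac{\kappa_4t}{12}\sum_i\E\,\partial_i^4\Phi(Y)+\text{remainder}.$$

Write $Y_i^{(j)}=\partial_i^jY$. Then $Y_i^{(1)}$ has $L^p$ norm at most $\Gamma/n$, and $|Y_i^{(j)}|\le\Gamma n^{1-j}$ for $j\ge2$. In particular, $Y_i^{(1)}$ changes by at most $\Gamma|\xi_i|/n$ on the segment appearing in the remainder.

First take $\Phi(y)=y$. By \eqref{eq:der}, the derivative is $O(\Gamma/n)$. Hence $\E Y=O(\Gamma/n)$ for all $t$, and so $\|Y\|_{L^p}\le\Gamma$.

For the other choices of $\Phi$, each term of $\partial_i^5\Phi(Y)$ has $L^p$ norm at most $\Gamma n^{-3}$. The remainder is therefore $O(\Gamma/n)$. Next,
$$\partial_i^3\Phi(Y)=\Phi'Y_i^{(3)}+3\Phi''Y_i^{(1)}Y_i^{(2)}+\Phi'''(Y_i^{(1)})^3 .$$
After summation over $i$, each of the three terms has expectation $O(\Gamma/n)$. For the first, use the last bound in \eqref{eq:der}. For the second, replace $\partial_i^2S$ by $w_i$ and use the last bound in \eqref{eq:mom}. The third is immediate.

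In $\partial_i^4\Phi(Y)$, every term except $3\Phi''(Y_i^{(2)})^2$ has $L^p$ norm at most $\Gamma n^{-3}$. In that term we again replace $\partial_i^2S$ by $w_i$. We conclude that
\begin{equation}\label{eq:ode}
\frac d{dt}\E\Phi(Y)=\kappa_4\,t\,\mathcal K(S)\,\E\Phi''(Y)+O(\Gamma/n).
\end{equation}

By Propositions \ref{prop:reduction} and \ref{prop:gauss}, $\mathcal K(S)\to v_4$ and $\E_GY^2\to v_G>0$. Taking $\Phi(y)=y^2$ in \eqref{eq:ode} gives $\E Y^2\to v_G+\kappa_4v_4=\sigma^2$ at $t=1$.

At $t=0$, Chatterjee's second order Poincar\'e inequality \cite{Ch} bounds the total variation distance from $Y$ to the Gaussian law with the same mean and variance by
$$O\big(\sup|\nabla Y|\,\sup\|\nabla^2Y\|_{op}/\Var_GY\big)=O(\Gamma/n).$$
Solving \eqref{eq:ode} with $\Phi(y)=e^{i\lambda y}$ now gives $\E e^{i\lambda Y}\to e^{-\lambda^2(v_G+\kappa_4v_4)/2}$ at $t=1$. \qed

\section{Characteristic functions: proof of Theorem \ref{thm:char}}

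Let $\xi'$ be an independent copy of $\xi$. The modulus of the characteristic function is at most
$$\exp\Big(-\Omega\Big(\E\sum_{k\in B}\dist\big((\xi-\xi')t_k/2\pi,\ \Z[i]\big)^2\Big)\Big).$$
With positive probability, $|\xi-\xi'|$ lies in a fixed compact subinterval of $(0,\infty)$. So it suffices to show that $\sum_k\dist(t_k,\Z[i])^2\ge L^\kappa$ whenever $L^\kappa\ll\|p\|+\|p'\|\ll L^A$. Suppose not. We may assume that Condition \ref{c2} holds with $i=1$.

On at least half of the rows of $B$, the sum of the squared distances is $O(L^{\kappa-1})$. By the Remez inequality, on at least three quarters of the rows the restrictions of $p,p'$ have total norm $\Omega(L^\kappa)$. Choose a row with both properties. On it,
$$t_j=q_1(j/L)e^{ij\theta_1}+q_2(j/L)e^{ij\theta_1'},\qquad0\le j\le L+O(1),$$
where $q_1,q_2$ have degree at most $K$ and $L^{\kappa-1}\ll\|q_1\|+\|q_2\|\ll L^A$.

The two frequencies are separated by $\Omega(L^{-1+\tau})$. Summation by parts therefore shows that any sequence of this form satisfies
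\begin{equation}\label{eq:orth}
\sum_{j\in I}|t_j|^2\asymp L(\|q_1\|+\|q_2\|)^2
\end{equation}
on any subinterval $I$ of length $\Omega(L)$. Let $m_j$ be a Gaussian integer nearest to $t_j$. Then $|t_j-m_j|\ll L^{-1/4}$ throughout the row.

{\bf Differencing.} The operator $(\nabla_ht)_j=t_{j+h}-t_j$ preserves the form of the sequence. It acts on $q_1$ as $(e^{ih\theta_1}-1)\mathrm{Id}+O(h/L)$, and similarly on $q_2$.

By Dirichlet's principle there is $1\le h_0\le L^{\tau/2}$ such that both $e^{ih_0\theta_1}$ and $e^{ih_0\theta'_1}$ are within $O(L^{-\tau/4})$ of $1$. For a large constant $r$, we thus have $\nabla_{h_0}^rt=o(1)$. Hence $\nabla^r_{h_0}m=o(1)$, and by integrality $\nabla_{h_0}^rm=0$.

So $m_j$ is a polynomial of degree less than $r$ on each residue class modulo $h_0$. It follows that $\nabla_h^rm=0$, and hence $|\nabla_h^rt|\ll L^{-1/4}$, for every multiple $h$ of $h_0$, wherever these differences are defined.

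By Condition \ref{c1}, $\|h_0\theta_1/2\pi\|_{\R/\Z}\ge L^{-1+\tau}$. So some multiple $h\ll L^{1-\tau/2}$ of $h_0$ has $|e^{ih\theta_1}-1|\ge1$. For this $h$, the operator $\nabla_h^r$ acts on $q_1$ with a bounded inverse. Applying \eqref{eq:orth} to $\nabla_h^rt$ gives $\|q_1\|\ll L^{-1/4}$. In the same way $\|q_2\|\ll L^{-1/4}$.

Consequently all $m_j$ vanish, and \eqref{eq:orth} yields
$$L^{\kappa-1}\gg\sum_j|t_j|^2\gg L^{2\kappa-1},$$
a contradiction. When $p'=0$, the argument does not use $\theta'$. \qed

\end{document}
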